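# God's number for quantum circuits: the optimal cost of approximating an arbitrary unitary

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1995 Knill proved that some $n$-qubit unitaries need $\Omega(4^n/n)$ two-qubit gates even at constant error. The best upper bound has been the $O(4^n)$ of exact synthesis. We close this gap. With $L=\log(1/\varepsilon)$, the worst-case number of gates at operator-norm error $\varepsilon$ is $\Theta(4^nL/(n+L))$, and the upper bound holds on a line of qubits with no ancillas. For Clifford+$T$ circuits on $w\le 2^{n/2-1}$ qubits we determine the optimal size, depth and $T$-count, and attain all three at once. In particular, the ancilla-free size is $\Theta(4^nL/\log n)$. The same results hold for state preparation, with $2^n$ in place of $4^n$.

## 1. Introduction

Throughout, $n\ge 8$, $N=2^n$, $0<\varepsilon\le 1/2$ and $L=\log(1/\varepsilon)$. Logarithms are binary and all implied constants are absolute. A *target* is an $n$-qubit unitary or state. We put
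$$D=4^n\ \text{ for unitaries},\qquad D=2^n\ \text{ for states}.$$

A circuit $C$ on $w\ge n$ qubits *$\varepsilon$-approximates* a unitary $U$ if, for some phase $\varphi$ and all unit vectors $\psi$,
$$\|C(\psi\otimes|0\rangle)-e^{i\varphi}U\psi\otimes|0\rangle\|\le\varepsilon .$$
It $\varepsilon$-approximates a state $v$ if $\|C|0\rangle-e^{i\varphi}v\otimes|0\rangle\|\le\varepsilon$ for some $\varphi$.

How many gates does the hardest target need? For Boolean functions, the Shannon–Lupanov theorem says that the counting bound $2^n/n$ is tight [11]. We prove the analogue for unitaries.

### Previous results

**Arbitrary two-qubit gates.** Knill [7] proved the lower bound $\Omega(D/n)$ at constant error. Exact synthesis takes $\Theta(D)$ gates [12, 13, 21]. Rosenthal [18] approximated *states* with $O(2^nL/n)$ gates from a finite set, for $L\le\mathrm{poly}(n)$, using exponentially many ancillas. To my knowledge, no $o(4^n)$ bound was known for unitaries, with any number of ancillas. The recent oracle synthesis theorem [16] does not count the gates inside its oracle.

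**Finite gate sets.** Without ancillas, counting gives the lower bound $\Omega(DL/\log n)$; see Nielsen and Chuang [15, §4.5.4] for states. For unitaries, the September 2026 survey [22] lists $O(4^n(n+L))$ as the best Clifford+$T$ size. Nie and Zi [14] implement Boolean oracles on $w$ qubits in size $O(2^n/\log w)$ and depth $O(2^n/w)$.

One can insert [14] or [18] into the standard decompositions of a unitary. But each of the $2^n$ factors then needs error $\varepsilon/2^n$, so at constant error the result still misses the lower bound by a factor $n$.

**$T$-count with limited space.** The lower bound for unitaries is $\Omega(4^n/w)$ [20]. The construction of Low, Kliuchnikov and Schaeffer [10] matches it up to factors polynomial in $n+L$.

### New results

**Theorem 1 (arbitrary one- and two-qubit gates).** Every target has an ancilla-free $\varepsilon$-approximation with
$$O\!\left(\frac{DL}{n+L}\right)$$
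gates, acting on neighbouring qubits of a line. This is optimal even with unlimited ancillas and all-to-all connectivity. With all-to-all connectivity, the worst-case ancilla-free depth is $\Theta\big(DL/(n(n+L))\big)$.

**Theorem 2 (gates $H,S^{\pm1},T^{\pm1},\mathrm{CNOT}$).** Let $n\le w\le 2^{n/2-1}$. Every target is $\varepsilon$-approximated by a single circuit on $w$ qubits with
$$\text{size }O\!\left(\frac{DL}{\log w}\right),\qquad \text{depth }O\!\left(\frac{DL}{w\log w}\right),\qquad T\text{-count }O\!\left(\frac{DL}{w}\right).$$
Each bound is optimal for $w$ qubits. With unlimited ancillas and $L\le 2^n$, the worst-case size is $\Theta(DL/n)$.

The contribution is the upper bounds. The lower bounds are standard counting arguments, which we include in Section 6.

### Method

Demaine, Demaine, Eisenstat, Lubiw and Winslow [3] showed that the counting bound $n^2/\log n$ for Rubik's Cube is tight. Their commutator "columns, rows, columns, rows" affects only the intersection of the chosen rows and columns. Grouping rows by their pattern on a narrow strip, as in Lupanov's method, then lets each move serve logarithmically many cells.

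We treat the table of angles of a multiplexed rotation as a face of the cube. For Clifford+$T$, the commutator and the grouping carry over (Section 5). Two further ingredients are needed.

- A continuous gate should serve about $n/L$ cells. We achieve this with a low-rank approximation modulo $2\pi$ (Section 4).
- The errors of exponentially many factors must not accumulate. A greedy descent builds any unitary from states of only *constant* accuracy (Section 3).

## 2. Preliminaries

Let $d(U,V)=\min_\varphi\|U-e^{i\varphi}V\|$, in operator norm. Errors in $d$ are subadditive under products.

Every circuit we construct equals $V\otimes I$ exactly, for some unitary $V$ on the $n$ data qubits. We call such circuits *tidy* and identify them with $V$. Their ancillas may start in any state. A subcircuit *borrows* a wire if it uses the wire but acts on it as the identity.

For $\phi:\{0,1\}^k\to\mathbb R$, the *multiplexed rotation* with $k$ controls is
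$$R(\phi)=\sum_x|x\rangle\langle x|\otimes e^{i\phi(x)Z}.$$
It may act on any $k+1$ data qubits. We use the same term with $Y$ in place of $Z$. The two versions are conjugate by $SH$ on the target qubit, so it suffices to construct $R(\phi)$. For a Boolean function $f$, the *oracle* $X_f$ maps $|x,t\rangle$ to $|x,t\oplus f(x)\rangle$.

We use the following published facts.

- **(F1)** [12] Up to phase, every $n$-qubit unitary is a product of $O(N)$ multiplexed rotations.
- **(F2)** [13] Up to phase, every state is $M_{n-1}\cdots M_0|0^n\rangle$, where $M_k$ is a product of two multiplexed rotations with $k$ controls.
- **(F3)** [1] A one-qubit gate with $k\ge1$ controls has an exact ancilla-free circuit of $O(k^2)$ CNOT and one-qubit gates. A NOT with $k$ controls has a circuit of $O(k)$ NOT, CNOT and Toffoli gates that borrows one wire. The Toffoli gate has an exact three-qubit Clifford+$T$ circuit [15].
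- **(F4)** [2, 5] For $0<\delta\le1/2$, every one-qubit unitary is within $d$-distance $\delta$ of a word of length $O(\log(1/\delta))$ in $H$ and $T$.
- **(F5)** [19] Every diagonal unitary on $h$ qubits has an exact ancilla-free circuit of CNOT and one-qubit gates of depth $O(2^h/h)$. We use this only for the depth claim of Theorem 1.

## 3. Unitaries from coarse states

For a unit vector $u$ and $|\mu|=1$, define the unitary
$$G(u,\mu)=I+(\mu-1)uu^*.$$
Knill [7] writes $U$ as a product of $N$ such factors, using its exact eigenvectors. We show that crude approximations suffice, provided that we recompute the eigenvector after every step.

**Lemma 3.** Let $\mathcal N\subset\mathbb C^N$ be a set of unit vectors. Suppose that for every unit vector $v$ there is $u\in\mathcal N$ with $|\langle u,v\rangle|^2\ge7/8$. Then every unitary $U$ is within operator-norm distance $\varepsilon$ of a product of $O(NL)$ factors $G(u,\mu)$ with $u\in\mathcal N$.

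*Proof.* For a unitary $W$, put
$$\Phi(W)=\|W-I\|_F^2=2N-2\operatorname{Re}\operatorname{tr}W,\qquad \eta=\|W-I\|.$$
Choose a unit eigenvector $v$ of $W$ whose eigenvalue $\lambda$ satisfies $|\lambda-1|=\eta$. Choose $u\in\mathcal N$ as in the hypothesis, and let $u'$ be its component orthogonal to $v$. Then $\|u'\|^2\le1/8$.

The operator $W-\lambda I$ kills $v$, preserves $v^\perp$, and has norm at most $2\eta$. Hence
$$u^*Wu=\lambda+e,\qquad |e|=|u'^*(W-\lambda I)u'|\le\eta/4 .$$
Set $W'=W\,G(u,\bar\lambda)$. Then
$$\operatorname{tr}W'=\operatorname{tr}W+(1-\lambda)+(\bar\lambda-1)e .$$
Since $2\operatorname{Re}(1-\lambda)=\eta^2$, we obtain
$$\Phi(W')\le\Phi(W)-\eta^2+2\eta\cdot\frac\eta4=\Phi(W)-\frac{\eta^2}{2}.\tag{1}$$

Start at $W=U$ and repeat this step until $\eta\le\varepsilon$. Initially $\Phi\le4N$. We always have $\eta^2\ge\Phi/N$, so each step multiplies $\Phi$ by at most $1-1/(2N)$. After $\lceil4N\ln(2/\varepsilon)\rceil$ steps, therefore, $\Phi\le N\varepsilon^2$. By (1), each further step lowers $\Phi$ by more than $\varepsilon^2/2$, so there are at most $2N$ further steps.

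At the end, $\|UG_1\cdots G_m-I\|\le\varepsilon$. Since $G(u,\mu)^{-1}=G(u,\bar\mu)$, the product $G_m^{-1}\cdots G_1^{-1}$ is as required. ∎

A *cost* is a nonnegative function on tidy circuits that is subadditive under concatenation and unchanged by inversion.

**Proposition 4.** Suppose that for all $0\le k<n$ and $0<\delta\le1/2$, every multiplexed rotation with $k$ controls is within $d$-distance $\delta$ of a tidy circuit of cost at most
$$K\,2^{-(n-k)/3}\log(1/\delta).\tag{2}$$
Then every state has a tidy $\varepsilon$-approximation of cost $O(KL)$, and every unitary has one of cost $O(KNL)$.

*Proof.* For a state, use (F2) and approximate both rotations in $M_{n-j}$ to error $\varepsilon2^{-j-1}$. The total error is at most $\varepsilon$. The cost is at most
$$2K\sum_{j\ge1}2^{-j/3}(L+j+1)=O(KL).$$

For a unitary with $L\ge n$, use (F1) with error $\Theta(\varepsilon/N)$ per rotation. The cost is $O(KN(L+n))=O(KNL)$.

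Now let $L<n$. Apply the result for states with error $1/4$. It gives a set $\mathcal N$ satisfying the hypothesis of Lemma 3, in which every $u$ is *exactly* $V_u|0^n\rangle$ for a tidy circuit $V_u$ of cost $O(K)$. Apply Lemma 3 with error $\varepsilon/2$. Each of the resulting $m=O(NL)$ factors satisfies the exact identity
$$G(u,\mu)=V_u\,G(|0^n\rangle,\mu)\,V_u^{-1}.$$

It remains to approximate the middle factor to error $\varepsilon/(2m)$. By (F3), it consists of $O(n^2)$ CNOT and one-qubit gates. Up to phase, each of these is a product of $O(1)$ multiplexed rotations with at most one control. As $L<n$, it suffices to approximate each rotation with $\log(1/\delta)=O(n)$. By (2), the middle factor then costs $O(Kn^32^{-n/3})=O(K)$. The total cost is $O(Km)$. ∎

## 4. Continuous gates

The next lemma gives a matrix with $J$ times as many rows as columns whose column space is nearly dense modulo $2\pi$. It is in the spirit of coin-weighing matrices [8].

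**Lemma 5.** Let $0<\delta\le1/2$, $b=\lceil3\log(1/\delta)\rceil+7$ and $B=2^b$. For each integer $J\ge1$ there is a $JB^{J-1}\times B^{J-1}$ matrix $A$, with entries in $\{0,\pm1\}$, that has the following property. For every real vector $t$ there is a real vector $\theta$ such that each coordinate of $A\theta-t$ is within $\delta$ of $2\pi\mathbb Z$.

*Proof.* Let $F$ be the $B\times B$ Walsh–Hadamard matrix with entries $\pm1$, so that $F^2=BI$. Congruences below are coordinatewise modulo $2\pi$.

*Claim.* For all $p,q\in\mathbb R^B$ there is $p'$ with $\|p'-p\|_\infty\le\delta$ and $Fp'\equiv q$.

Choose independent random variables $\xi_i\equiv(q-Fp)_i$ of mean zero, each supported on two consecutive representatives of its class. Put $p'=p+F\xi/B$. Then $Fp'=Fp+\xi\equiv q$. By Hoeffding's inequality and a union bound,
$$\Pr\big[\|F\xi/B\|_\infty>\delta\big]\le2B\exp\!\left(-\frac{B\delta^2}{2\pi^2}\right)\le2B\exp(-B^{1/3})<1.$$
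Here we used $B\ge128\,\delta^{-3}$ and $B\ge2^{10}$. This proves the claim.

Let $F_j$ act as $F$ on the $j$th factor of $(\mathbb R^B)^{\otimes(J-1)}$. Put $A_0=I$ and $A_j=F_j\cdots F_1$. Each $A_j$ is a tensor product of copies of $F$ and $I$, so its entries lie in $\{0,\pm1\}$. Let $A$ be the vertical stack of $A_0,\dots,A_{J-1}$, and split $t$ into the corresponding blocks $t_0,\dots,t_{J-1}$.

Set $\theta_{J-1}=t_{J-1}$ and work backwards. The matrix $F_j$ is a direct sum of copies of $F$. So, given $\theta_j$, the claim provides $\theta_{j-1}$ with
$$\|\theta_{j-1}-t_{j-1}\|_\infty\le\delta,\qquad F_j\theta_{j-1}\equiv\theta_j .$$
Integer matrices preserve congruences, so $A_j\theta_0\equiv\theta_j$ for every $j$. Take $\theta=\theta_0$. ∎

**Lemma 6.** For $0<\delta\le1/2$, every multiplexed rotation with $k$ controls is within distance $\delta$ of an ancilla-free circuit on the $n$-qubit line with
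$$O\!\left(\frac{2^k\log(1/\delta)}{k+1}+n^2\right)$$
gates. It also has an exact such circuit with $O(2^k+n^2)$ gates.

*Proof.* With $O(n^2)$ swaps we can put the qubits in any order and restore the order afterwards.

*Exact circuit.* We use the Gray-code construction [12]. Place control $x_i$ at distance $i$ from the target qubit $t$, and expand
$$\phi(x)=\sum_{\sigma\in\{0,1\}^k}\hat\phi_\sigma(-1)^{\sigma\cdot x}.$$
Run through all $\sigma$ in the cyclic reflected Gray code. One CNOT per step keeps the value $t\oplus\sigma\cdot x$ on the target qubit, where we apply $e^{i\hat\phi_\sigma Z}$. Control $x_i$ is used at most $2^{k-i+1}$ times, and each use costs $O(i)$ neighbouring gates. The total is $O(2^k)$.

*Approximate circuit.* Take $b=O(\log(1/\delta))$ from Lemma 5. If $k<8b$, the exact circuit suffices. Otherwise let $J$ be the largest power of two with $Jb\le k/4$, so that $J>k/(8b)$. The matrix $A$ of Lemma 5 has $2^r$ rows and $2^r/J$ columns, where
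$$r=\log J+b(J-1)\le k/40+k/4\le k/3 .$$

Write $x=(a,y)$, with $a\in\{0,1\}^r$, $y\in\{0,1\}^h$ and $h=k-r\ge2r$. Apply Lemma 5 to the vector $\phi(\cdot,y)$, separately for each $y$. We get functions $\theta_c(y)$, one for each column $c$ of $A$, such that
$$\phi'(a,y)=\sum_cA_{ac}\,\theta_c(y)$$
is everywhere within $\delta$ of $\phi$ modulo $2\pi$. Hence $\|R(\phi')-R(\phi)\|\le\delta$.

Each column of $A$ is a difference of two $0/1$ vectors. So $R(\phi')$ is a product of $2^{r+1}/J$ rotations of the form $R(f\theta)$, where $f=f(a)$ is Boolean and $\theta=\theta(y)$ is real. Each of them is a row–column commutator:
$$R(f\theta)=X_f\,R(-\theta/2)\,X_f\,R(\theta/2).\tag{3}$$
Indeed, the two half rotations cancel when $f(a)=0$. They add when $f(a)=1$, because $XZX=-Z$.

Place the register $a$ on one side of the target qubit and $y$ on the other. The rotations $R(\pm\theta/2)$ have only $h$ controls, so they cost $O(2^h)$. The oracle $X_f$ is a product of at most $2^r$ multiply controlled NOTs. By (F3) it costs $O(2^rr^3)=O(2^h)$, including swaps. The total is
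$$O(2^{r+h}/J)=O(2^kb/k).\qquad∎$$

**Upper bounds in Theorem 1.** Let the cost be the number of gates on the line. Since $n/(k+1)\le n-k$, Lemma 6 gives (2) with $K=O(N/n)$. Proposition 4 then gives $O(DL/n)$ gates. The exact circuits, with (F1) and (F2), give $O(D)$ gates. The smaller of these bounds is $O(DL/(n+L))$.

For depth with all-to-all connectivity, omit the swaps and replace each Gray-code circuit by (F5). The oracles in (3) have depth $O(2^rr^2)=O(2^h/h)$. Thus a multiplexed rotation has exact depth $O(2^k/(k+1))$ and approximate depth $O(2^k\log(1/\delta)/(k+1)^2)$. With depth as the cost, (2) holds with $K=O(N/n^2)$. We obtain depth $O(\min\{DL/n^2,\,D/n\})$, as claimed. ∎

## 5. Clifford+$T$ gates

### 5.1 Boolean oracles

In this subsection, circuits consist of NOT, CNOT and Toffoli gates, and arithmetic is over $\mathbb F_2$.

Let $\alpha$ and $\beta$ be disjoint registers. Suppose that $P$ performs $\alpha\mathrel{+}=g$ and $Q$ performs $\beta\mathrel{+}=\Lambda\alpha$, where the vector $g$ and the matrix $\Lambda$ depend only on other wires. Then
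$$\text{the sequence }P,Q,P,Q\text{ performs }\beta\mathrel{+}=\Lambda g\text{ and changes nothing else.}\tag{4}$$
This holds for all initial contents of $\alpha$, since $\Lambda(\alpha+g)+\Lambda\alpha=\Lambda g$.

The next lemma combines the row grouping of [3] with table lookup on borrowed wires, as in [10]. The bound in its Step 1 is known from work on CNOT circuits [6, 17]; we give a direct proof.

**Lemma 7.** Let $p\ge1$, $q=2^p$ and $r=q^2$. Every oracle with $4p$ inputs has a circuit on $8r$ wires with $O(r)$ Toffoli gates and depth $O(r/p)$. All wires other than the inputs and the output $t$ are borrowed.

*Proof.* Write the function as an $r\times r$ matrix $M_{ij}$. Here $i=(i',i'')$ and $j=(j',j'')$, and each of the four parts has $p$ bits. We borrow registers $y,z$ of $r$ bits each, registers $a,c$ of $q$ bits each, and $2r$ helper wires. The number of wires is $4r+2q+4p+1\le8r$. Standard basis vectors are written $e_j$.

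*Step 1: $z\mathrel{+}=My$, using only CNOTs.* Cut the columns of $M$ into $\lceil r/p\rceil$ strips of width at most $p$. Within each strip, group the rows by their pattern, which gives at most $q$ groups. Cut the groups into pieces of at most $q$ rows, which gives at most $q+r/q=2q$ pieces.

Consider a piece with row set $\mathcal R$, whose pattern has ones in the column set $\mathcal C$. Give it a helper wire $\gamma$, and apply (4) to
$$\gamma\mathrel{+}=\sum_{\ell\in\mathcal C}y_\ell\qquad\text{and}\qquad z_m\mathrel{+}=\gamma\quad(m\in\mathcal R).$$
This adds the piece's contribution to $My$ into $z$.

Process $q$ strips at a time, using at most $2r$ helpers. In such a batch, the CNOTs from $y$ to the helpers commute and form a bipartite graph of maximum degree at most $2q$. The CNOTs from the helpers to $z$ commute and form a bipartite graph of maximum degree at most $q$. By edge colouring, the batch has depth $O(q)$. There are $O(q/p)$ batches, so the total depth is $O(r/p)$.

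*Step 2: $y\mathrel{+}=e_j$.* Each of $a\mathrel{+}=e_{j'}$ and $c\mathrel{+}=e_{j''}$ takes $O(qp)$ gates, by (F3). The operation $y\mathrel{+}=a\otimes c$ takes $r$ Toffoli gates in depth $q$, by an edge colouring of $K_{q,q}$. One application of (4) gives $y\mathrel{+}=a\otimes e_{j''}$. A second gives $y\mathrel{+}=e_{j'}\otimes e_{j''}=e_j$.

*Step 3: $t\mathrel{+}=z_i$.* View $z$ as a $q\times q$ matrix. The operation $a\mathrel{+}=zc$ likewise takes $r$ Toffoli gates in depth $q$. Combining it with $c\mathrel{+}=e_{i''}$ by (4) gives $a\mathrel{+}=ze_{i''}$. The operation $t\mathrel{+}=a_{i'}$ takes $O(qp)$ gates, by (F3). Another application of (4) gives $t\mathrel{+}=z_{i'i''}$.

Steps 2 and 3 use $O(r)$ Toffoli gates and have depth $O(qp)=O(r/p)$.

Finally, (4) applied to Steps 2 and 1 gives $z\mathrel{+}=Me_j$. Applied to this operation and Step 3, it gives $t\mathrel{+}=M_{ij}$. ∎

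**Lemma 8.** Let $w\ge k+2$ and $v=\min\{w,2^{k/2}\}$. Every oracle with $k$ inputs has a circuit on $w$ wires, borrowing the spare ones, with
$$O(2^k/v)\text{ Toffoli gates and depth }O\!\left(\frac{2^k}{v\log(2v)}\right).$$

*Proof.* If $v<32$, then $k$ is bounded and (F3) suffices. Otherwise let $r=4^p$ be the largest power of four with $8r\le v$. Then $p\ge1$, $r=\Theta(v)$ and $4p\le k$. Also $k\le2v=O(r)$.

We first show how to add inputs. Suppose that $1\le j\le j_1\le k$, and that all oracles with $j$ inputs have Toffoli count at most $\tau$ and depth at most $\Delta$ on $w$ wires. We claim that oracles with $j_1$ inputs have
$$\text{Toffoli count }O\big(2^{j_1-j}(\tau+j_1)\big)\quad\text{and depth }O\big(2^{j_1-j}(\Delta+j_1)\big).\tag{5}$$
Split the input as $(x',x'')$, where $x''$ has $j$ bits, and let $s$ be a spare wire. For each possible value $\xi$ of $x'$, apply (4) to
$$s\mathrel{+}=f(\xi,x'')\qquad\text{and}\qquad t\mathrel{+}=[x'=\xi]\,s .$$
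The first operation is an oracle with $j$ inputs. It may borrow all other wires, including $x'$ and $t$. The second takes $O(j_1)$ gates by (F3), borrowing a wire of $x''$. This proves (5).

Start from Lemma 7, and apply (5) with $j=4p$ and $j_1=\min\{k,6p\}$. Since $j_1=O(r/p)$, we get Toffoli count $O(2^{j_1}/r)$ and depth $O(2^{j_1}/(rp))$.

If $k>6p$, apply (5) once more, from $6p$ inputs to $k$. Now $\tau=O(r^2)$ and $\Delta=O(r^2/p)$, and these bounds absorb the term $k=O(r)$. In both cases the result has Toffoli count $O(2^k/r)$ and depth $O(2^k/(rp))$. ∎

### 5.2 Rotations from oracles

As in [4], we use Boolean oracles to select the letters of a one-qubit word. The following version needs no clean workspace.

**Lemma 9.** For $0<\delta\le1/2$, the rotation $R(\phi)$ is within distance $\delta$ of a product of $O(\log(1/\delta))$ factors. Each factor is either an oracle $X_f$ on the same controls and target qubit, or a one-qubit Clifford+$T$ gate on the target qubit.

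*Proof.* Call a product of such factors a *program*. On each control value $x$, a program acts as a one-qubit unitary. Write $\sim$ for equality up to a phase, which may depend on $x$.

We have $TT=S$ and $TXTX\sim I$. Hence the program $TX_{1-f}TX_{1-f}$ acts as $S^{f(x)}$ up to phase. Next, $SHSHS\sim H$ and $HH=I$, so
$$S^{f(x)}HS^{f(x)}HS^{f(x)}\sim H^{f(x)}.$$
The one-qubit Clifford group modulo phases is finite and generated by $H$ and $S$. Therefore any family $(C_x)$ of one-qubit Cliffords is realized, up to phases, by a program of bounded length.

By (F4), choose words $W_x$ in $H$ and $T$, of length $O(\log(1/\delta))$, with
$$d(W_x,e^{i\phi(x)Z/4})\le\delta/4 .$$
Each word $W_x^2$ contains an even number of letters $T$. After padding with $S^{-1}TT=I$, they all contain the same number $m=O(\log(1/\delta))$. Thus
$$W_x^2\sim C_{0,x}\,T\,C_{1,x}\,T\cdots T\,C_{m,x}$$
for suitable Cliffords $C_{j,x}$. It follows that some program $V$ of length $O(\log(1/\delta))$ acts as $V_x\sim W_x^2$. In particular, $d(V_x,e^{i\phi(x)Z/2})\le\delta/2$.

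In the commutator $VXV^{-1}X$, the unknown phases cancel. On each $x$ it is therefore within operator-norm distance $\delta$ of
$$e^{i\phi(x)Z/2}Xe^{-i\phi(x)Z/2}X=e^{i\phi(x)Z}.\qquad∎$$

**Upper bounds in Theorem 2.** Define
$$\operatorname{cost}(C)=w\cdot(T\text{-count of }C)+w\log w\cdot(\text{depth of }C).$$

First let $k\le n-2$, and put $v=\min\{w,2^{k/2}\}$. Since $w\le2^{n/2}$, we have
$$w/v\le2^{(n-k)/2},\qquad \log w\le(n-k)\log(2v).$$
By Lemma 8 and (F3), an oracle with $k$ inputs has a tidy circuit of cost
$$O\big(2^k\,2^{(n-k)/2}(n-k)\big)=O\big(N2^{-(n-k)/3}\big).$$
A single gate costs $O(w\log w)=O(N2^{-n/3})$. So Lemma 9 gives (2) with $K=O(N)$.

For $k=n-1$ there may be no spare wire. Single out one control $c$, and write $\phi(x',c)=\phi_0(x')+(-1)^c\phi_1(x')$. Then
$$R(\phi)=R(\phi_0)\,\mathrm{CNOT}_{c\to t}\,R(\phi_1)\,\mathrm{CNOT}_{c\to t}.$$
Both rotations on the right have $n-2$ controls, so (2) holds in this case too.

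Proposition 4 now gives cost $O(DL)$. This proves the bounds on $T$-count and depth. The size is at most $w$ times the depth. Taking $w=\lfloor2^{n/2-1}\rfloor$ gives size $O(DL/n)$. ∎

## 6. Lower bounds

We follow Knill's volume argument [7]. Fix $\rho<1$. Let $u$ be a uniformly random unit vector in an $m$-dimensional complex subspace. Its squared overlap with a fixed unit vector of that subspace has the $\mathrm{Beta}(1,m-1)$ distribution. Hence $u$ lies within distance $\rho$ of any fixed complex line with probability at most $\rho^{2(m-1)}$.

If a circuit $C$ $\rho$-approximates $U$, then each column $Ue_j$ lies within $\rho$ of the line spanned by $(I\otimes\langle0|)\,C(e_j\otimes|0\rangle)$. Reveal the columns of a Haar-random $U$ one at a time. It follows that $C$ approximates a set of unitaries of measure at most $\rho^{N(N-1)}$. For states the bound is $\rho^{2(N-1)}$. Both are at most $\rho^{0.9D}$.

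Consequently, if $\mathcal M$ circuits, counted up to phase, suffice to $\rho$-approximate all targets, then
$$\log\mathcal M\ge0.9\,D\log(1/\rho).\tag{6}$$

**Arbitrary gates.** Suppose that $s$ gates always suffice. We may assume that $s\le D$ and that there are at most $n+2s$ qubits. Replace each gate by a nearest point of an $\varepsilon/(2s)$-net of $U(4)$, which has $(s/\varepsilon)^{O(1)}$ elements. This leaves $2^{O(s(n+L))}$ circuits, and the error becomes at most $\rho=3\varepsilon/2$. Since $\log(1/\rho)\ge0.4L$, inequality (6) gives
$$s=\Omega\big(DL/(n+L)\big).$$
Without ancillas, each layer has at most $n$ gates, which gives the depth bound. This completes the proof of Theorem 1. ∎

**Clifford+$T$ size and depth.** There are at most $(2w^2)^s$ circuits with at most $s$ gates on $w$ qubits. So (6) gives $s=\Omega(DL/\log w)$, and hence depth $\Omega(DL/(w\log w))$.

With unlimited ancillas, we may assume that $w\le n+2s$ and $s\le DL$. If $L\le2^n$, then $\log w=O(n)$, so $s=\Omega(DL/n)$.

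**$T$-count.** Move all Clifford gates to one end of the circuit. Up to phase, a circuit of $T$-count at most $\tau$ becomes a Clifford times $\tau$ factors $e^{\pm i\pi P/8}$, where each $P$ is a Pauli string, possibly the identity. There are at most $2^{2w^2+3w}\le2^{3w^2}$ Cliffords up to phase. Hence (6) gives
$$3w^2+(2w+1)\tau\ge0.9\,DL.$$
Since $3w^2\le0.75N\le0.75DL$, we get $\tau=\Omega(DL/w)$. This completes the proof of Theorem 2. ∎

## 7. Scope

The results are asymptotic, and the constants have not been optimized. Theorem 2 uses the exact implementation of the Toffoli gate, so we do not claim it for every finite universal gate set. We also do not determine the $T$-count of unitaries with unlimited ancillas. At constant error, the best bounds I know for that problem are $\Omega(2^n)$ [4] and $\widetilde O(2^{8n/7})$ [9].
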